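\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Law}{\operatorname{Law}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\begin{document}

\title{On linear response and the approach to equilibrium\\ for typical Hamiltonian particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
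\maketitle

\begin{abstract}
We study two long time problems of classical statistical mechanics for almost every potential in an explicit family of arbitrarily small, finitely smooth random perturbations of a given one. No ergodicity or hyperbolicity is assumed. We first show that, with sufficiently many degrees of freedom, every absolutely continuous ensemble converges weakly as time goes to infinity. In particular, ergodicity implies mixing. Secondly, we answer van Kampen's objection for the response of these systems to a static field. Kubo's formula holds up to times polynomial in the inverse field strength, and it holds uniformly for all times when the field strength tends to zero outside a set of density zero.
\end{abstract}

\section{Introduction}

Polarization, magnetization and many other reactions of matter to a weak field are computed from equilibrium time correlations \cite{green,kubo,kth}. At the microscopic level, an isolated classical system of $N$ particles on the torus $\T^D=\R^D/\Z^D$ is governed by
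\begin{gather}\label{eq:newton}
\dot q=p,\qquad \dot p=-\nabla V_u(q),\qquad V_u(q):=\sum_{\mathbf i}u(q^{\mathbf i}).
\end{gather}
Here $q=(q^1,\ldots,q^N)$, the sum runs over the ordered $k$-tuples $\mathbf i=(i_1,\ldots,i_k)$ of distinct labels, and $q^{\mathbf i}=(q^{i_1},\ldots,q^{i_k})$. Thus $u$ is a function on $\T^d$ with
\[
d:=kD .
\]
External and pair potentials are of this form for every $2\le k\le N$, and $k=N$ gives all potentials for identical particles. We write $H_u=\frac12|p|^2+V_u$ for the energy, $\Phi^u_t$ for the flow, and $\langle\cdot\rangle$ for the average under the Gibbs distribution proportional to $e^{-\beta H_u}$.

Suppose that the system is in equilibrium and that a field with potential $-\eps B$, where $B=V_b$, is switched on at $t=0$. The response of an observable $A$ per unit field is
\begin{gather}\label{eq:response}
R_\eps(t):=\frac{\langle A\circ\Phi_t^{u-\eps b}\rangle-\langle A\rangle}{\eps}.
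\end{gather}
Kubo's formula predicts that $R_\eps(t)$ is close to
\begin{gather}\label{eq:kubo}
R_0(t):=\beta\big\langle (A-A\circ\Phi^u_t)B\big\rangle=\beta\int_0^t\big\langle (A\circ\Phi^u_\tau)\,\dot B\big\rangle\,d\tau .
\end{gather}
For fixed $t$ this follows from Gr\"onwall's inequality, with an error $C|\eps|e^{Ct}$. Van Kampen \cite{vankampen} objected that perturbed and unperturbed trajectories really do separate exponentially, so that the derivation is void after a time of order $\log(1/|\eps|)$. The mathematical form of his objection is the question whether the limits $\eps\to0$ and $t\to\infty$ can be interchanged. This is known as the long time problem of linear response; see \cite[section 5.2]{jpr} and \cite[section 13.2]{djp}.

The usual reply is that ensembles are more stable than trajectories \cite{kth,mprv}. Proofs have relied on strong mixing mechanisms. Linear response is known for the periodic Lorentz gas \cite{cels}, for uniformly hyperbolic and certain partially hyperbolic systems \cite{ruelle97,dolgopyat,ruelle09}, and for stochastic dynamics with a spectral gap \cite{hairermajda}. It can fail for nonuniformly hyperbolic maps \cite{baladi}. These mechanisms are not available for \eqref{eq:newton} with a general potential, and smooth Hamiltonian systems are generically not even ergodic \cite{markusmeyer}.

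A more basic question comes first, namely whether \eqref{eq:response} has a limit as $t\to\infty$. This is the problem of the approach to equilibrium in the sense of Gibbs: does the solution of the Liouville equation converge weakly, without averaging in time? The answer is positive for mixing systems. Kozlov and Treschev \cite{kozlovtreschev} proved it for nondegenerate integrable systems and for systems with a scaling symmetry, and Thomine \cite{thomine} studied the property under the name of Keplerian shear. We know of no such result for potentials without special structure.

This work has two aims. The first is to prove the approach to equilibrium for almost every potential, when $d$ is large compared with the smoothness (Theorem \ref{thm:relax}). The second is to solve the long time problem for \eqref{eq:response} in the same generality. We prove that almost surely
\begin{gather}\label{eq:introuniform}
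\sup_{t\ge0}|R_\eps(t)-R_0(t)|\longrightarrow0
\end{gather}
as $\eps\to0$ outside a set of density zero at the origin (Theorem \ref{thm:alltime}). We also prove an error bound for every $\eps$ and every $d\ge3$ which replaces van Kampen's time $\log(1/|\eps|)$ by a power of $1/|\eps|$ (Theorem \ref{thm:poly}). The exponent tends to $2$ as $d\to\infty$.

Let us explain what ``almost every'' means. In the spirit of prevalence \cite{hsy}, we start from an arbitrary smooth $u_0$ and add a random function of regularity $s>2$ and of arbitrarily small amplitude. The potential is drawn once, and it depends neither on $\eps$ nor on $t$. Our conclusions concern the deterministic flow of this one potential. For $C^2$ potentials, the approach to equilibrium and \eqref{eq:introuniform} need $d\ge13$. So they hold for any $N\ge5$ particles in three dimensions with a smooth pair interaction, after an arbitrarily small five-body correction.

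The proof splits the potential into a coarse part and a sum of independent pieces supported in small cubes. By Liouville's theorem few trajectories visit a given cube, so a correlation function concentrates around its mean over the pieces. Conversely, a given trajectory visits few cubes, and on these a smooth perturbation can be absorbed into the law of the pieces. No two trajectories are ever shown to stay close. That an average over smoothly distributed parameters can restore linear response was observed by Wormell and Gottwald \cite{wormellgottwald} for large heterogeneous collections of maps. Here a single Hamiltonian system performs such an average by itself.

The remaining sections are arranged in the following way. Section \ref{sec:model} introduces the ensembles and the random potentials. Section \ref{sec:stab} establishes the stability estimate for correlation functions. In section \ref{sec:app} we apply it to the two problems above and discuss the scope of the results. Section \ref{sec:ex} shows that some potentials have to be excluded.

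\section{The models}\label{sec:model}

Throughout, $N,D,k$ and $\beta>0$ are fixed, and $d=kD\ge3$. We put $n=ND\geq d$ and denote by $m$ the number of terms in \eqref{eq:newton}. Points of the phase space $\T^n\times\R^n$ are written $z=(q,p)$.

\subsection{The ensembles}

For $u\in C^2(\T^d)$ the flow $\Phi_t^u$ is global and preserves $dz$ and $H_u$. Given $E\in\R$ and $(q,\omega)\in\T^n\times\mathbb S^{n-1}$, put
\begin{gather}\label{eq:initial}
w:=\sqrt{2(E-V_u(q))_+},\qquad z:=(q,w\omega).
\end{gather}
The unnormalized microcanonical measure $\lambda^u_E$ on $\{H_u=E\}$ is defined by
\begin{gather}\label{eq:micro}
\int\chi\,d\lambda_E^u:=\iint\chi(z)\,w^{n-2}\,dq\,d\omega .
\end{gather}
Polar coordinates in $p$ give $dz=d\lambda_E^u\,dE$. Hence, for continuous compactly supported $\chi$ and fixed $t$, we have $\int\chi\circ\Phi_t^u\,d\lambda^u_E=\int\chi\,d\lambda^u_E$ for almost every $E$. Both sides are continuous in $E$ because $n\ge3$. So $\lambda_E^u$ is invariant for every $E$.

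We treat two ensembles at the same time:
\begin{gather}\label{eq:ensembles}
\lambda^u:=\lambda^u_{E_0}\ \text{ for a fixed } E_0\in\R,\qquad\text{or}\qquad d\lambda^u:=e^{-\beta H_u}dz .
\end{gather}
We call them the microcanonical and the canonical case. In both, $\lambda^u=\int\lambda_E^u\,\sigma(dE)$, with $\sigma=\delta_{E_0}$ or $\sigma(dE)=e^{-\beta E}dE$ respectively. For bounded Lipschitz functions $A,B$ on the phase space, the correlation function is
\begin{gather}\label{eq:F}
F(u;t):=\int (A\circ\Phi_t^u)\,B\,d\lambda^u=\iiint G(u;t,E,q,\omega)\,dq\,d\omega\,\sigma(dE),
\end{gather}
where, with $w$ and $z$ given by \eqref{eq:initial},
\[
G(u;t,E,q,\omega):=w^{n-2}A(\Phi^u_tz)B(z).
\]

Suppose that $\|V_u\|_\infty\le C_0$ with $C_0\ge1$. By conservation of energy, the trajectory issued from \eqref{eq:initial} has speed at most $v_E:=2\sqrt{|E|+C_0}$, also when $w=0$. Moreover,
\begin{gather}\label{eq:energybounds}
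|G|\le\|A\|_\infty\|B\|_\infty v_E^{n-2},\qquad G=0\ \text{ if }E\le -C_0,\qquad \int_{E>-C_0}v_E^{n}\,\sigma(dE)<\infty .
\end{gather}

\subsection{The random potentials}

Fix a real number $s>2$ and an integer $K>s+d+2$. Let $\varphi\in C^{K-2}(\R^d)$ be the tensor product cardinal B-spline of order $K$, which is supported in $[0,K]^d$. For $j\ge0$ and $\nu\in I_j:=\{0,\ldots,2^j-1\}^d$, set
\[
\varphi_{j,\nu}(x):=\sum_{l\in\Z^d}\varphi\big(2^j(x+l)-\nu\big),\qquad x\in\T^d .
\]
Then $\sum_\nu|\partial^\alpha\varphi_{j,\nu}|\le C2^{j|\alpha|}$ for $|\alpha|\le K-2$. A linear combination of the $\varphi_{j,\nu}$, $\nu\in I_j$, is called a spline of level $j$. We use three standard facts, in which $C$ depends only on $K$ and $d$ (see \cite[Chapters 4, 8 and 12]{schumaker}):
\begin{enumerate}[(S1)]
\item A spline of level $j$ is also a spline of level $j+1$.
\item One has $\max_\nu|c_\nu|\le C\|\sum_\nu c_\nu\varphi_{j,\nu}\|_\infty$.
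\item For $f\in C^K(\T^d)$ there is a spline $f_j$ of level $j$ with $\|f-f_j\|_\infty\le C2^{-jK}\|f\|_{C^K}$.
\end{enumerate}
For $\nu\in I_j$ and $i\le j$, let $\nu|i:=\lfloor 2^{i-j}\nu\rfloor\in I_i$ be the dyadic ancestor of $\nu$ at level $i$.

\begin{assumption}\label{ass:u}
Let $u_0\in C^\infty(\T^d)$ and $\delta>0$ be arbitrary. Let $\xi_{j,\nu}$ and $\zeta_{j,\nu}$ ($j\ge0$, $\nu\in I_j$) be independent random variables with density $\varrho(x)=\cos^2(\pi x/2)\mathbf 1_{|x|\le1}$. The potential is
\begin{gather}\label{eq:random}
u=u_0+\delta\sum_{j\ge0}\sum_{\nu\in I_j}2^{-js}a_{j,\nu}\,\xi_{j,\nu}\,\varphi_{j,\nu},\qquad
a_{j,\nu}:=\exp\Big(\sum_{i=0}^j2^{-i}\zeta_{i,\nu|i}\Big).
\end{gather}
\end{assumption}

The symbols $\bbP$ and $\E$ always refer to these variables, never to the initial state of the particles.

\begin{remark}\label{rmk:small}
Since $e^{-2}\le a_{j,\nu}\le e^2$, every sample satisfies $\|u-u_0\|_{C^r}\le C\delta$ for each integer $r<s$. The factors $a_{j,\nu}$ randomize the local amplitude. They allow us to compare $u$ with its multiples, which is needed in Theorems \ref{thm:relax} and \ref{thm:alltime}.
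\end{remark}

\section{A stability analysis for correlation functions}\label{sec:stab}

We now estimate how $F(u;t)$ depends on the potential. Comparing trajectories gives the following bounds.

\begin{proposition}\label{pro:gronwall}
Let $u,u'$ lie in a bounded subset of $C^2(\T^d)$ and let $t,t'\ge0$. Then $|F(u;t)-F(u;t')|\le C|t-t'|$. In the canonical case one also has
\begin{gather}\label{eq:gronwall}
|F(u;t)-F(u';t)|\le Ce^{Ct}\|u-u'\|_{C^1}.
\end{gather}
\end{proposition}
\begin{proof}
Along a trajectory of energy $E$ one has $|\dot z|\le Cv_E$, and the first claim follows from \eqref{eq:energybounds}. Gr\"onwall's inequality gives $|\Phi_t^uz-\Phi_t^{u'}z|\le Ce^{Ct}\|u-u'\|_{C^1}$ uniformly in $z$. Together with $\|e^{-\beta H_u}-e^{-\beta H_{u'}}\|_{L^1}\le C\|u-u'\|_\infty$, this yields \eqref{eq:gronwall}.
\end{proof}

The main estimate of this paper removes the exponential for typical potentials.

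\begin{theorem}\label{thm:stab}
Let Assumption \ref{ass:u} hold, and consider either ensemble in \eqref{eq:ensembles}. Let $\theta\in[-1,1]$ and $f\in C^K(\T^d)$ be deterministic, suppose that $\|u_0\|_{C^K},\|f\|_{C^K}\le L$, and put $\eta:=|\theta|+\|f\|_{C^K}$. Then for all $T\ge1$, $t\in[0,T]$, $y>0$ and $\ell=2^{-J}$ with $J\in\{0,1,\ldots\}$, the inequality
\begin{gather}\label{eq:stab}
\big|F(e^\theta u+f;t)-F(u;t)\big|\le C\Big(y\,T\ell^{\frac{d-2}2}+\eta\,T^{\frac12}\ell^{-s-\frac12}\Big)
\end{gather}
holds with probability at least $1-4e^{-y^2}$. The constant $C$ does not depend on $\theta,T,t,y,J$, and it depends on $u_0$ and $f$ only through $L$.
\end{theorem}

Three lemmas are needed. Fix $J$ and $\ell=2^{-J}$. For $\mu\in I_J$, the \emph{block} $\mu$ consists of the indices $(j,\nu)$ with $j\ge J$ and $\nu|J=\mu$. The corresponding functions $\varphi_{j,\nu}$ are supported in the closed cube
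\[
Q_\mu:=\ell\big(\mu+[0,K+1]^d\big)\ \bmod\ \Z^d .
\]
Each point lies in at most $(K+2)^d$ of these cubes. We split the potential as
\begin{gather}\label{eq:split}
u=\bar u+\sum_{\mu\in I_J}u_\mu ,
\end{gather}
where $\bar u$ is the sum of $u_0$ and the terms of \eqref{eq:random} with $j<J$, and $u_\mu$ is the sum of the terms in block $\mu$. Let $\mathcal F_J$ be the $\sigma$-algebra generated by all variables with $j<J$. Given $\mathcal F_J$, the function $\bar u$ is fixed and the $u_\mu$ are independent. Finally, define the closed set
\[
Z_\mu:=\{q\in\T^n:\ q^{\mathbf i}\in Q_\mu\text{ for some }\mathbf i\}.
\]

The first lemma shows that a single cube has little influence, however unstable the flow is.

\begin{lemma}\label{lmm:influence}
Let $u,u'\in C^2(\T^d)$ agree outside $Q_\mu$, and let $\|V_u\|_\infty,\|V_{u'}\|_\infty\le C_0$. Then for $T\ge1$ and $t\in[0,T]$,
\[
|F(u;t)-F(u';t)|\le CT\ell^{d-1},
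\]
where $C$ depends on $u,u'$ only through $C_0$.
\end{lemma}
\begin{proof}
Fix $E>-C_0$. The potentials $V_u$ and $V_{u'}$ agree on the open set $\T^n\setminus Z_\mu$. Suppose that the trajectory issued from \eqref{eq:initial} avoids $Z_\mu$ during $[0,T]$ for one of them. By uniqueness it is then also the trajectory for the other, and the two values of $G$ coincide. So the set $\mathcal B$ of those $(q,\omega)$ whose trajectory meets $Z_\mu$ is the same for $u$ and $u'$, and only $\mathcal B$ contributes to the difference.

A trajectory that meets $Z_\mu$ is within distance $\ell$ of it at one of the times $i\ell/v_E\in[0,T]$, $i\in\Z$. There are at most $2v_ET/\ell$ such times. The $\ell$-neighborhood of $Z_\mu$ has volume at most $C\ell^d$, so by \eqref{eq:micro} the states with position in it have $\lambda_E^u$-measure at most $Cv_E^{n-2}\ell^d$. Since $\lambda_E^u$ is invariant,
\[
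\iint_{\mathcal B}|G(u;t,E,q,\omega)|\,dq\,d\omega\le C\iint_{\mathcal B}w^{n-2}\,dq\,d\omega\le Cv_E^{n-1}T\ell^{d-1}.
\]
The same bound holds for $u'$. Integration in $E$ using \eqref{eq:energybounds} finishes the proof.
\end{proof}

Recall the Hellinger affinity $\Aff(P,\tilde P):=\int\sqrt{dP\,d\tilde P}$ of two probability measures. It is multiplicative over finite and countable products \cite{kakutani}, and it does not decrease when the same measurable map is applied to both measures. By the Cauchy--Schwarz inequality,
\begin{gather}\label{eq:tv}
\int|dP-d\tilde P|\le2\sqrt{2\big(1-\Aff(P,\tilde P)\big)} .
\end{gather}
The second lemma absorbs a perturbation into the blocks.

\begin{lemma}\label{lmm:absorb}
Under the assumptions of Theorem \ref{thm:stab}, condition on $\mathcal F_J$. Then
\begin{gather}\label{eq:split2}
e^\theta u+f=\bar u+\sum_{\mu\in I_J}\tilde u_\mu ,
\end{gather}
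where $\tilde u_\mu$ depends only on the variables of block $\mu$. Both $u_\mu$ and $\tilde u_\mu$ take values in
\[
\Omega_\mu:=\{h\in C^2(\T^d):\ h=0\text{ outside }Q_\mu,\ \|h\|_\infty\le C\},
\]
and their conditional laws satisfy
\begin{gather}\label{eq:blockaff}
\Aff(\Law u_\mu,\Law\tilde u_\mu)\ge1-C\eta^2\ell^{-2s}.
\end{gather}
The constants do not depend on $J$, $\mu$ or the values of the conditioned variables.
\end{lemma}
\begin{proof}
Put $g:=(e^\theta-1)\bar u+f$. This is the sum of $g':=(e^\theta-1)(\bar u-u_0)$ and $g'':=(e^\theta-1)u_0+f$. By (S1), $g'$ is a spline of level $J$. Also $\|g'\|_\infty+\|g''\|_{C^K}\le C\eta$. With the splines $g_j''$ from (S3), write
\[
g=(g'+g''_J)+\sum_{j>J}(g''_j-g''_{j-1}).
\]
By (S1)--(S3), this is an expansion
\[
g=\sum_{j\ge J}\sum_{\nu\in I_j}g_{j,\nu}\varphi_{j,\nu},\qquad |g_{j,\nu}|\le C\eta\,2^{-K(j-J)},
\]
whose coefficients are fixed by the conditioning. It converges in $C^2$. Define
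\[
\tilde u_\mu:=e^\theta u_\mu+\sum_{(j,\nu)\in\text{block }\mu}g_{j,\nu}\varphi_{j,\nu}.
\]
Then \eqref{eq:split2} holds, and $u_\mu,\tilde u_\mu\in\Omega_\mu$.

By \eqref{eq:random}, $\tilde u_\mu$ is obtained from the formula for $u_\mu$ by the substitutions
\begin{gather}\label{eq:shift}
\zeta_{J,\mu}\to\zeta_{J,\mu}+\frac\theta\ell,\qquad
\xi_{j,\nu}\to\xi_{j,\nu}+c_{j,\nu},\qquad c_{j,\nu}:=\frac{2^{js}g_{j,\nu}}{\delta e^\theta a_{j,\nu}} .
\end{gather}
Indeed, the first substitution multiplies every $a_{j,\nu}$ in the block by $e^\theta$. The shifts $c_{j,\nu}$ depend on the $\zeta$'s but not on the $\xi$'s. The block has $2^{di}$ indices of level $J+i$. Hence, uniformly in the $\zeta$'s,
\[
\sum_{(j,\nu)\in\text{block }\mu}c_{j,\nu}^2\le C\eta^2\ell^{-2s}\sum_{i\ge0}2^{(d+2s-2K)i}\le C\eta^2\ell^{-2s}.
\]
Since $\sqrt\varrho\in H^1(\R)$ and $\|(\sqrt\varrho)'\|_{L^2}^2=\pi^2/4$, for every $c\in\R$ we have
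\[
1-\Aff\big(\varrho,\varrho(\cdot-c)\big)=\tfrac12\big\|\sqrt\varrho-\sqrt{\varrho(\cdot-c)}\big\|_{L^2}^2\le2c^2 .
\]
Thus the laws of the $\zeta$'s before and after \eqref{eq:shift} have affinity at least $1-2\theta^2\ell^{-2}$. Given any common value of the $\zeta$'s, the two conditional laws of the $\xi$'s are product measures with affinity at least $1-C\eta^2\ell^{-2s}$. Integrating first in $\xi$ and then in $\zeta$, we see that the joint laws have affinity at least $1-2\theta^2\ell^{-2}-C\eta^2\ell^{-2s}$. As $s>1$ and $|\theta|\le\eta$, this implies \eqref{eq:blockaff}.
\end{proof}

For $J=0$ there is only one block and no conditioning. In this case \eqref{eq:tv} and \eqref{eq:blockaff} give
\begin{gather}\label{eq:quasi}
|\bbP(u+f\in\mathcal G)-\bbP(u\in\mathcal G)|\le C\|f\|_{C^K}\qquad\text{for all Borel sets }\mathcal G\subset C^2(\T^d).
\end{gather}

The third lemma says that one pays only for the blocks that are visited. It is a Hellinger version of the relative entropy bound for exploration algorithms used in percolation; see for instance \cite{dewanmuirhead}.

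\begin{lemma}\label{lmm:local}
Let $P=\bigotimes_{\mu\in I}P_\mu$ and $\tilde P=\bigotimes_{\mu\in I}\tilde P_\mu$ be probability measures on a finite product $\Omega=\prod_{\mu\in I}\Omega_\mu$, with $\Aff(P_\mu,\tilde P_\mu)\ge1-\Delta$ for all $\mu$. Let $\Psi:\Omega\to[-1,1]$ and $\cS:\Omega\to2^I$ be measurable, with $|\cS|\le M$ for some $M\ge1$. Suppose that
\begin{gather}\label{eq:stopping}
h'_\mu=h_\mu\ \text{ for all }\mu\in\cS(h)\quad\Longrightarrow\quad\cS(h')=\cS(h)\ \text{ and }\ \Psi(h')=\Psi(h).
\end{gather}
Then $|\int\Psi\,dP-\int\Psi\,d\tilde P|\le2\sqrt{2M\Delta}$.
\end{lemma}
\begin{proof}
We may assume that $\Delta<1$. Let $\pi_\mu:=(P_\mu+\tilde P_\mu)/2$ and $\pi:=\bigotimes\pi_\mu$. For any family $r=(r_\mu)$ of probability densities with respect to the $\pi_\mu$, put
\[
r_\cS(h):=\prod_{\mu\in\cS(h)}r_\mu(h_\mu).
\]
By \eqref{eq:stopping}, for each $I'\subset I$ the functions $\mathbf 1_{\cS=I'}$ and $\Psi\mathbf 1_{\cS=I'}$ depend only on the coordinates in $I'$. Integrating out the other coordinates and summing over $I'$ gives
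\begin{gather}\label{eq:stoppeddensity}
\int r_\cS\,d\pi=1,\qquad\int\Psi\,r_\cS\,d\pi=\int\Psi\prod_{\mu\in I}r_\mu\,d\pi .
\end{gather}
Let $p_\mu,\tilde p_\mu$ be the densities of $P_\mu,\tilde P_\mu$, and choose $r_\mu:=\sqrt{p_\mu\tilde p_\mu}/\Aff(P_\mu,\tilde P_\mu)$. Then
\[
\int\sqrt{p_\cS\,\tilde p_\cS}\,d\pi\ge(1-\Delta)^M\int r_\cS\,d\pi\ge1-M\Delta .
\]
By \eqref{eq:stoppeddensity}, $p_\cS$ and $\tilde p_\cS$ are probability densities under which $\Psi$ has the means $\int\Psi\,dP$ and $\int\Psi\,d\tilde P$. The claim follows from \eqref{eq:tv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Write $\tilde u:=e^\theta u+f$. We work conditionally on $\mathcal F_J$ and denote the conditional expectation by $\E_J$. Since the cubes have bounded overlap, all potentials
\[
u^h:=\bar u+\sum_{\mu\in I_J}h_\mu,\qquad h\in\Omega:=\prod_{\mu\in I_J}\Omega_\mu,
\]
satisfy $\|V_{u^h}\|_\infty\le C_0$, with a deterministic $C_0$ independent of $J$. Both $u$ and $\tilde u$ are of this form.

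\subsubsection*{Step 1. Concentration}

McDiarmid's inequality \cite{mcdiarmid} states the following. If a function of independent variables changes by at most $c_i$ when its $i$th variable is changed, then it deviates from its mean by more than $y(\sum c_i^2)^{1/2}$ with probability at most $2e^{-2y^2}$.

We apply it to $h\mapsto F(u^h;t)$, once with $h=(u_\mu)$ and once with $h=(\tilde u_\mu)$. There are $\ell^{-d}$ variables, and Lemma \ref{lmm:influence} allows $c_\mu=CT\ell^{d-1}$. Hence, with conditional probability at least $1-4e^{-y^2}$,
\begin{gather}\label{eq:step1}
|F(u;t)-\E_JF(u;t)|+|F(\tilde u;t)-\E_JF(\tilde u;t)|\le Cy\,T\ell^{\frac{d-2}2}.
\end{gather}

\subsubsection*{Step 2. Comparison of the means}

Fix $E>-C_0$ and $(q,\omega)$. For $h\in\Omega$, consider the trajectory of the potential $u^h$ issued from \eqref{eq:initial}. Let $\cS(h)$ be the set of $\mu$ such that this trajectory meets $Z_\mu$ during $[0,T]$. The sets $\{h:\mu\in\cS(h)\}$ are closed, so $\cS$ is measurable.

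Each of the $m$ curves $\tau\mapsto q^{\mathbf i}(\tau)$ can be cut into at most $2v_ET/\ell$ arcs of length at most $\ell$, and each arc meets a bounded number of cubes. Therefore
\[
|\cS(h)|\le M:=Cv_ET/\ell\qquad\text{for all }h\in\Omega .
\]
Suppose that $h'_\mu=h_\mu$ for $\mu\in\cS(h)$. Then $V_{u^{h'}}=V_{u^h}$ outside the closed set $\bigcup_{\mu\notin\cS(h)}Z_\mu$, which the trajectory avoids. So the initial speed and the trajectory on $[0,T]$ are the same for $h'$ and $h$. This verifies \eqref{eq:stopping} for any constant multiple $\Psi$ of $h\mapsto G(u^h;t,E,q,\omega)$.

Lemmas \ref{lmm:absorb} and \ref{lmm:local}, with the bound on $G$ in \eqref{eq:energybounds}, now give
\[
\big|\E_JG(\tilde u;t,E,q,\omega)-\E_JG(u;t,E,q,\omega)\big|\le Cv_E^{n-2}\Big(\frac{v_ET}{\ell}\,\eta^2\ell^{-2s}\Big)^{1/2}.
\]
Integrating in $(q,\omega,E)$, we obtain
\begin{gather}\label{eq:step2}
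|\E_JF(\tilde u;t)-\E_JF(u;t)|\le C\eta\,T^{\frac12}\ell^{-s-\frac12}.
\end{gather}

\subsubsection*{Step 3. Conclusion}

The constants in \eqref{eq:step1} and \eqref{eq:step2} are deterministic. Adding the two estimates and removing the conditioning proves \eqref{eq:stab}.
\end{proof}

The Gaussian tail in Theorem \ref{thm:stab} is strong enough to pay for the exponential in \eqref{eq:gronwall}. This gives an estimate for all field strengths simultaneously.

\begin{corollary}\label{cor:uniform}
Let Assumption \ref{ass:u} hold, let $b\in C^\infty(\T^d)$, and consider the canonical case. Almost surely there is $C(u)<\infty$ such that
\begin{multline}\label{eq:uniform}
\big|F(e^\theta(u-\eps'b);t)-F(u-\eps b;t)\big|\\
\le C(u)\Big(T^{\frac32}(1+J)^{\frac12}\ell^{\frac{d-2}2}+(|\theta|+|\eps-\eps'|)\,T^{\frac12}\ell^{-s-\frac12}\Big)
\end{multline}
for all $\theta,\eps,\eps'\in[-1,1]$, $T\ge1$, $t\in[0,T]$ and $\ell=2^{-J}$, $J\ge0$.
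\end{corollary}
\begin{proof}
It suffices to consider integer $T$. The potential $u-\eps b$ satisfies Assumption \ref{ass:u} with $u_0-\eps b$ in place of $u_0$. So for fixed $(\theta,\eps,\eps',t)$, Theorem \ref{thm:stab} applies with $f=e^\theta(\eps-\eps')b$, and its constant is uniform in these parameters.

Choose a grid in $[-1,1]^3\times[0,T]$ of mesh $e^{-C_1T}\ell^{d+s+1}$, with $C_1$ large. It has at most $e^{C_2T(1+J)}$ points. Take $y^2=(C_2+1)T(1+J)$. Outside an event of probability $4e^{-T(1+J)}$, the estimate \eqref{eq:uniform} then holds at all grid points with a deterministic constant.

By Proposition \ref{pro:gronwall}, the left side of \eqref{eq:uniform} is Lipschitz in $(\theta,\eps,\eps',t)$ with constant $Ce^{CT}$. The right side is Lipschitz with constant $CT^{1/2}\ell^{-s-1/2}$. Passing to the nearest grid point therefore changes each side by at most $C\ell^{d}$, which is absorbed by the first term on the right. So the estimate extends to all parameters.

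Since $\sum_{T\ge1,J\ge0}e^{-T(1+J)}<\infty$, almost surely only finitely many pairs $(T,J)$ are exceptional. These are covered by enlarging $C(u)$, because $F$ is bounded.
\end{proof}

\section{Applications to statistical mechanics}\label{sec:app}

For a function $A$ on the phase space we write
\[
A_S:=\frac1S\int_0^SA\circ\Phi_\tau^u\,d\tau,\qquad A^*:=\lim_{S\to\infty}A_S .
\]
If $A\in L^2(\lambda^u)$, the ergodic theorems of von Neumann and Birkhoff show that the limit exists in $L^2(\lambda^u)$ and almost everywhere, and that $A^*$ is invariant.

\subsection{The approach to equilibrium}

\begin{theorem}\label{thm:relax}
Let Assumption \ref{ass:u} hold with $d>4s+4$.
\begin{enumerate}[(i)]
\item Fix $E_0\in\R$. Almost surely, for all $A,B\in L^2(\lambda_{E_0}^u)$,
\[
\lim_{t\to\infty}\int(A\circ\Phi_t^u)\,B\,d\lambda^u_{E_0}=\int A^*B\,d\lambda^u_{E_0}.
\]
In particular, the flow is mixing on every ergodic component of positive measure in $\{H_u=E_0\}$.
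\item Almost surely, for all $\rho\in L^1(dz)$ and all $A\in L^\infty(dz)$,
\[
\lim_{t\to\infty}\int(A\circ\Phi_t^u)\,\rho\,dz=\int A^*\rho\,dz .
\]
\end{enumerate}
\end{theorem}

The link with section \ref{sec:stab} is that multiplying the potential by a constant rescales time. For homogeneous potentials, Kozlov and Treschev \cite{kozlovtreschev} obtain such a rescaling by varying the energy. We obtain it by varying the potential. Define
\[
u^{[\theta]}:=e^\theta u+(1-e^\theta)E_0/m\quad\text{(microcanonical)},\qquad u^{[\theta]}:=e^\theta u\quad\text{(canonical)}.
\]

\begin{lemma}\label{lmm:scaling}
For $u$ in a bounded subset of $C^2(\T^d)$, $|\theta|\le1$ and all $t\ge0$,
\[
\big|F(u^{[\theta]};t)-F(u;e^{\theta/2}t)\big|\le C|\theta| .
\]
\end{lemma}
\begin{proof}
Let $c:=e^{\theta/2}$ and $\Lambda(q,p):=(q,cp)$. In both cases the force is multiplied by $c^2$, so $\Phi_t^{u^{[\theta]}}\circ\Lambda=\Lambda\circ\Phi^u_{ct}$. In the microcanonical case $E_0-V_{u^{[\theta]}}=c^2(E_0-V_u)$, and \eqref{eq:micro} gives
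\[
F(u^{[\theta]};t)=c^{n-2}\int A(\Lambda\Phi^u_{ct}z)B(\Lambda z)\,d\lambda^u_{E_0}.
\]
In the canonical case $H_{u^{[\theta]}}\circ\Lambda=c^2H_u$, and so
\[
F(u^{[\theta]};t)=c^{n}\int A(\Lambda\Phi^u_{ct}z)B(\Lambda z)\,e^{-\beta c^2H_u}dz .
\]
On $\{H_u=E\}$ the map $\Lambda$ moves points by at most $C|\theta|v_E$. Moreover $|c-1|\le|\theta|$ and $\|e^{-\beta c^2H_u}-e^{-\beta H_u}\|_{L^1}\le C|\theta|$. Since $A$ and $B$ are bounded and Lipschitz, the claim follows from \eqref{eq:energybounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relax}]
We treat both ensembles together. Let $A,B$ first be bounded and Lipschitz, and abbreviate $F(t):=F(u;t)$.

\subsubsection*{Step 1. The correlation function varies slowly}

Since $d>4s+4$, we can choose $a$ with $2/(d-2)<a<1/(2s+1)$. Then choose $\gamma>0$ such that
\[
1-a\,\tfrac{d-2}2\le-2\gamma,\qquad -\tfrac12+a\big(s+\tfrac12\big)\le-\gamma .
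\]
Fix $\tau>0$, let $t\ge\max(1,2\tau)$, and put $\theta:=2\log(1+\tau/t)\le2\tau/t$. Then $e^{\theta/2}t=t+\tau$. Apply Theorem \ref{thm:stab} to $u^{[\theta]}$, with $T=t$, $y=t^\gamma$ and the dyadic $\ell\in(t^{-a}/2,t^{-a}]$. Here $\eta\le C\tau/t$. Together with Lemma \ref{lmm:scaling}, this gives
\[
\bbP\big(|F(t+\tau)-F(t)|>C(1+\tau)t^{-\gamma}\big)\le4\exp(-t^{2\gamma}).
\]
These probabilities are summable along $t_l=\sqrt l$, $l\in\mathbb N$. Hence, almost surely, $F(t_l+\tau)-F(t_l)\to0$ for all rational $\tau>0$. The function $F$ is Lipschitz by Proposition \ref{pro:gronwall}, and $t_{l+1}-t_l\to0$. Therefore, almost surely,
\begin{gather}\label{eq:slow}
\lim_{t\to\infty}\big(F(t+\tau)-F(t)\big)=0\qquad\text{for all }\tau>0 .
\end{gather}

\subsubsection*{Step 2. Identification of the limit}

Since $A^*$ and $\lambda^u$ are invariant, for all $t\geq0$ and $S>0$ we have
\begin{align*}
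\Big|\frac1S\int_0^SF(t+\tau)\,d\tau-\int A^*B\,d\lambda^u\Big|
&=\Big|\int\big((A_S-A^*)\circ\Phi^u_t\big)B\,d\lambda^u\Big|\\
&\le\|A_S-A^*\|_{L^2(\lambda^u)}\|B\|_{L^2(\lambda^u)} .
\end{align*}
For fixed $S$, \eqref{eq:slow} and dominated convergence show that the average on the left differs from $F(t)$ by $o(1)$. Letting $t\to\infty$ and then $S\to\infty$ gives $F(t)\to\int A^*B\,d\lambda^u$.

Almost surely this holds for all $A,B$ in a fixed countable family of Lipschitz functions which is uniformly dense among the continuous functions vanishing at infinity. Such a family is dense in $L^2(\lambda^u)$. The maps $A\mapsto A\circ\Phi_t^u$ and $A\mapsto A^*$ are contractions, so the convergence extends to all $A,B\in L^2(\lambda^u)$.

In the microcanonical case this is (i). The last sentence of (i) follows by taking $A,B$ supported in the component, on which $A^*$ is the mean of $A$. In the canonical case we obtain (ii) for $\rho=Be^{-\beta H_u}$ with $B\in L^2(\lambda^u)$. These $\rho$ are dense in $L^1(dz)$, and $A$ is bounded, so (ii) follows.
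\end{proof}

\subsection{Linear response}

From now on we are in the canonical case. We fix a bounded Lipschitz observable $A$ and a function $b\in C^\infty(\T^d)$, and we take $B=V_b$. Recall $R_\eps$ and $R_0$ from \eqref{eq:response} and \eqref{eq:kubo}.

\begin{theorem}\label{thm:poly}
Let Assumption \ref{ass:u} hold with any $d\ge3$, and put $\alpha:=(d-2)/(d+2s-1)$. Almost surely there is $C(u)<\infty$ such that, for all $0<|\eps|\le1$ and $T\ge1$,
\begin{gather}\label{eq:poly}
\sup_{0\le t\le T}|R_\eps(t)-R_0(t)|\le C(u)\,|\eps|^\alpha\,T^{\frac32-\alpha}\sqrt{\log(2T/|\eps|)} .
\end{gather}
In particular, the error tends to zero with $\eps$ uniformly on $0\le t\le|\eps|^{-\kappa}$, for every
\[
\kappa<\frac{2(d-2)}{d+6s+1}.
\]
\end{theorem}

For larger $d$ the restriction on time disappears. A measurable set $\mathcal E\subset\R$ is said to have density one at $0$ if $|\mathcal E\cap[-r,r]|/(2r)\to1$ as $r\to0$.

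\begin{theorem}\label{thm:alltime}
Let Assumption \ref{ass:u} hold with $d>4s+4$. Almost surely the following statements hold.
\begin{enumerate}[(i)]
\item There is a set $\mathcal E$ of density one at $0$ such that
\begin{gather}\label{eq:alltime}
\lim_{\eps\to0,\ \eps\in\mathcal E}\ \sup_{t\ge0}|R_\eps(t)-R_0(t)|=0 .
\end{gather}
All the limits below exist, and
\begin{gather}\label{eq:interchange}
\lim_{\eps\to0,\ \eps\in\mathcal E}\ \lim_{t\to\infty}R_\eps(t)=\lim_{t\to\infty}\ \lim_{\eps\to0}R_\eps(t)=\beta\big\langle(A-A^*)B\big\rangle .
\end{gather}
\item If $d>6s+5$ and $A^*$ is almost everywhere a function of $H_u$, then \eqref{eq:alltime} holds with no restriction on $\eps$.
\end{enumerate}
\end{theorem}

Both proofs start from the standard reduction of the response to a correlation function of the perturbed flow. Write
\[
H^\eps:=H_{u-\eps b}=H_u-\eps B,\qquad\Phi^\eps_t:=\Phi_t^{u-\eps b},\qquad F_\eps(t):=F(u-\eps b;t).
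\]

\begin{lemma}\label{lmm:reduction}
For all $0<|\eps|\le1$ and $t\ge0$,
\[
|R_\eps(t)-R_0(t)|\le C\big(|F_\eps(t)-F_0(t)|+|\eps|\big).
\]
\end{lemma}
\begin{proof}
Let $\mathcal Z:=\int e^{-\beta H_u}dz$. We have $e^{-\beta H_u}=e^{-\beta\eps B}e^{-\beta H^\eps}$, and $e^{-\beta H^\eps}dz$ is invariant under $\Phi_t^\eps$. Therefore
\begin{align*}
\eps\mathcal ZR_\eps(t)&=\int(A\circ\Phi_t^\eps-A)\,(e^{-\beta\eps B}-1)\,e^{-\beta H^\eps}dz\\
&=\beta\eps\big(F_\eps(0)-F_\eps(t)\big)+\mathcal O(\eps^2).
\end{align*}
The remainder is uniform in $t$ because $A$ and $B$ are bounded. Since $\mathcal ZR_0(t)=\beta(F_0(0)-F_0(t))$ and $|F_\eps(0)-F_0(0)|\le C|\eps|$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Use Corollary \ref{cor:uniform} with $\theta=0$ to compare $F_\eps$ and $F_0$. Choose the dyadic $\ell$ with
\[
\ell\le(|\eps|/T)^{\frac2{d+2s-1}}<2\ell .
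\]
Then $1+J\le C\log(2T/|\eps|)$, and both $T^{3/2}\ell^{(d-2)/2}$ and $|\eps|T^{1/2}\ell^{-s-1/2}$ are at most $CT^{3/2}(|\eps|/T)^\alpha$. Lemma \ref{lmm:reduction} gives \eqref{eq:poly}. The last assertion follows from $\alpha/(\frac32-\alpha)=2(d-2)/(d+6s+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alltime}]
Let $\mathcal C$ be the Banach space of continuous functions on $[0,\infty)$ that have a limit at infinity, with the supremum norm. Unlike the space of all bounded continuous functions, $\mathcal C$ is separable. This is how Theorem \ref{thm:relax} will be used.

\subsubsection*{Step 1. Almost every field strength is a Lebesgue point}

For each fixed $\eps$, Theorem \ref{thm:relax}(ii) applies to $u-\eps b$. So, almost surely, $F_\eps(t)$ and $R_\eps(t)$ converge as $t\to\infty$. The set of $(u,\eps)$ for which they converge is Borel. By Fubini's theorem, almost surely they converge for $\eps=0$ and for almost every $\eps\in(-1,1)$.

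Fix such a $u$. The map $\eps\mapsto F_\eps\in\mathcal C$ is defined almost everywhere and is bounded. It is measurable, because point evaluations generate the Borel $\sigma$-algebra of $\mathcal C$. Since $\mathcal C$ is separable, the map is Bochner integrable. The Lebesgue differentiation theorem for Bochner integrable functions \cite[Theorem II.2.9]{diesteluhl} then gives
\begin{gather}\label{eq:lebesgue}
\lim_{r\to0}\frac1{2r}\int_{-r}^r\sup_{t\ge0}|F_{\eps_0+\eps}(t)-F_{\eps_0}(t)|\,d\eps=0
\end{gather}
for almost every $\eps_0\in(-1,1)$.

\subsubsection*{Step 2. Zero is a Lebesgue point}

Define
\[
\mathcal G:=\Big\{u'\in C^2(\T^d):\ \lim_{r\to0}\frac1{2r}\int_{-r}^r\sup_{t\ge0}|F(u'-\eps b;t)-F(u';t)|\,d\eps=0\Big\}.
\]
This set is Borel, because $F$ is jointly continuous and $t,r$ may be restricted to rational values. Statement \eqref{eq:lebesgue} says that $u-\eps_0b\in\mathcal G$. By Step 1 and Fubini's theorem, $\bbP(u-\eps_0b\in\mathcal G)=1$ for almost every $\eps_0$. For these $\eps_0$, \eqref{eq:quasi} gives $\bbP(u\in\mathcal G)\ge1-C|\eps_0|$. Letting $\eps_0\to0$, we find that $u\in\mathcal G$ almost surely.

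Put $e(\eps):=\sup_{t\geq0}|R_\eps(t)-R_0(t)|$. By Lemma \ref{lmm:reduction}, the numbers $e_l:=2^l\int_{|\eps|\le2^{-l}}e(\eps)\,d\eps$ tend to zero. From each shell $2^{-l-1}<|\eps|\le2^{-l}$, remove the points with $e(\eps)>\sqrt{e_l}$. By Markov's inequality they have measure at most $2^{-l}\sqrt{e_l}$. Remove also the null set of $\eps$ for which $R_\eps(t)$ does not converge. The remaining set $\mathcal E$ has density one at $0$ and satisfies \eqref{eq:alltime}.

For fixed $t$ we have $R_\eps(t)\to R_0(t)$ by Lemma \ref{lmm:reduction} and \eqref{eq:gronwall}. Theorem \ref{thm:relax}(ii) gives $R_0(t)\to\beta\langle(A-A^*)B\rangle$. With \eqref{eq:alltime}, this proves \eqref{eq:interchange} and completes (i).

\subsubsection*{Step 3. Removal of the exceptional set}

Let $d>6s+5$, and choose $a$ with $3/(d-2)<a<1/(2s+1)$. Fix $S>0$. For $\tau\in[0,S]$ and $t\ge\max(1,2S)$, apply Corollary \ref{cor:uniform} with $\eps'=\eps$, $T=t$, $\theta=2\log(1+\tau/t)$ and the dyadic $\ell\in(t^{-a}/2,t^{-a}]$. The right side of \eqref{eq:uniform} is at most
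\[
C(u)\Big(t^{\frac32-a\frac{d-2}2}\sqrt{\log(2t)}+S\,t^{-\frac12+a(s+\frac12)}\Big),
\]
which tends to zero. By Lemma \ref{lmm:scaling}, almost surely
\begin{gather}\label{eq:slowuniform}
\lim_{t\to\infty}\ \sup_{|\eps|\le1}\ \sup_{0\le\tau\le S}|F_\eps(t+\tau)-F_\eps(t)|=0\qquad\text{for every }S>0 .
\end{gather}

Suppose that $A^*$ is a function of $H_u$, and let $\vartheta>0$. There are a bounded continuous function $\psi$ and a time $S$ such that $\|A_S-\psi(H_u)\|_{L^2(\lambda^u)}<\vartheta$. Let $A_S^\eps:=S^{-1}\int_0^SA\circ\Phi_\tau^\eps\,d\tau$. As $S$ is fixed, dominated convergence shows that
\[
\|A^\eps_S-\psi(H^\eps)\|_{L^2(\lambda^{u-\eps b})}<\vartheta
\]
for all sufficiently small $|\eps|$. Put $c_\eps:=\int\psi(H^\eps)Be^{-\beta H^\eps}dz$. The function $\psi(H^\eps)$ is invariant under $\Phi_t^\eps$, so for these $\eps$ and all $t\geq0$,
\[
\Big|\frac1S\int_0^SF_\eps(t+\tau)\,d\tau-c_\eps\Big|\le C\vartheta .
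\]
By \eqref{eq:slowuniform} there is $t_0$, independent of $\eps$, such that $|F_\eps(t)-c_\eps|\le(C+1)\vartheta$ for $t\ge t_0$. This includes $\eps=0$. As $\eps\to0$ we have $c_\eps\to c_0$, and $F_\eps\to F_0$ uniformly on $[0,t_0]$ by \eqref{eq:gronwall}. Hence
\[
\limsup_{\eps\to0}\ \sup_{t\ge0}|F_\eps(t)-F_0(t)|\le2(C+1)\vartheta .
\]
Since $\vartheta$ is arbitrary, Lemma \ref{lmm:reduction} gives (ii).
\end{proof}

\subsection{Discussion}

We collect a few comments on what the theorems cover.

\begin{itemize}
\item Fix an integer $r\ge2$ and take $s$ slightly larger than $r$. Theorem \ref{thm:relax} and Theorem \ref{thm:alltime}(i) then apply for $d\ge4r+5$, and Theorem \ref{thm:alltime}(ii) for $d\ge6r+6$. Since $u_0$ and $\delta$ are arbitrary, Remark \ref{rmk:small} shows that the potentials satisfying their conclusions are dense in $C^r(\T^d)$.

\item Theorem \ref{thm:poly} needs no many-body forces. For two-body potentials $u(q^1,q^2)$ in three dimensions one has $d=6$, and Kubo's formula holds up to time $|\eps|^{-\kappa}$ for every $\kappa<8/(6s+7)$.

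\item We do not prove ergodicity, and the limit in Theorem \ref{thm:relax} need not be microcanonical. The theorem shows that, for these potentials, the mixing hypothesis of Gibbs is equivalent to the ergodic hypothesis of Boltzmann.

\item The results concern an isolated system with fixed $N$, a finitely smooth potential, and a conservative field that stays constant after it is switched on. We make no claim about time-dependent fields, steady currents or the thermodynamic limit. Theorems \ref{thm:relax} and \ref{thm:alltime} come without a rate. We do not know whether the set $\mathcal E$ in Theorem \ref{thm:alltime}(i) can be dispensed with when $A^*$ is not a function of the energy.
\end{itemize}

\section{An exceptional potential}\label{sec:ex}

We finally check that the conclusions of Theorem \ref{thm:relax}(ii) and Theorem \ref{thm:alltime} fail for some smooth potentials, for every $N$, $D$ and $k$.

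Let $W\in C^\infty(\T^D)$ equal $|x|^2/2$ near the origin and be positive away from the origin. Take $u(x^1,\ldots,x^k)=(N/m)W(x^1)$ and $b=u$. Then $V_u=B=\sum_iW(q^i)$ and $H^\eps=\frac12|p|^2+(1-\eps)V_u$. Put
\[
Y:=V_u(q)-\tfrac12|p|^2,\qquad A:=\chi(H_u)\,Y,
\]
where $\chi\ge0$ is smooth, $\chi(0)>0$, and $\chi$ is supported in a sufficiently small neighborhood of $0$. For $|\eps|<1/2$, every trajectory of $\Phi_t^\eps$ that meets the support of $A$ is then a harmonic oscillation of frequency $\sqrt{1-\eps}$.

For $\eps=0$ these trajectories satisfy $Y\circ\Phi^u_t=Y\cos2t+q\cdot p\,\sin2t$. We also have $B=(H_u+Y)/2$. Using the symmetries $p\to-p$ and $q\leftrightarrow p$, we get
\[
R_0(t)=\frac\beta2\big\langle\chi(H_u)Y^2\big\rangle(1-\cos2t).
\]
This has no limit as $t\to\infty$, although $A^*=0$ is a function of the energy.

For $0<|\eps|<1/2$, the function $R_\eps$ is periodic with frequencies in $\sqrt{1-\eps}\,\Z$, and this set does not contain $2$. Consequently,
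\[
\sup_{t\ge0}|R_\eps(t)-R_0(t)|\ge\lim_{T\to\infty}\Big|\frac1T\int_0^T\big(R_\eps(t)-R_0(t)\big)e^{-2it}\,dt\Big|=\frac\beta4\big\langle\chi(H_u)Y^2\big\rangle>0 .
\]
So \eqref{eq:alltime} fails for this potential along every sequence of nonzero $\eps$ tending to $0$.

\begin{thebibliography}{99}

\bibitem{baladi}
V.~Baladi.
Linear response, or else.
In \emph{Proceedings of the International Congress of Mathematicians, Seoul 2014}, Vol.~III, 525--545.

\bibitem{cels}
N.~I. Chernov, G.~L. Eyink, J.~L. Lebowitz, and Ya.~G. Sinai.
Steady-state electrical conduction in the periodic Lorentz gas.
\emph{Comm. Math. Phys.}, 154:569--601, 1993.

\bibitem{djp}
J.~Derezi\'nski, V.~Jak\v si\'c, and C.-A. Pillet.
Miniatures on open quantum systems.
arXiv:2601.20373, 2026.

\bibitem{dewanmuirhead}
V.~Dewan and S.~Muirhead.
Upper bounds on the one-arm exponent for dependent percolation models.
\emph{Probab. Theory Related Fields}, 185:41--88, 2023.

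\bibitem{diesteluhl}
J.~Diestel and J.~J. Uhl, Jr.
\emph{Vector Measures}.
American Mathematical Society, 1977.

\bibitem{dolgopyat}
D.~Dolgopyat.
On differentiability of SRB states for partially hyperbolic systems.
\emph{Invent. Math.}, 155:389--449, 2004.

\bibitem{green}
M.~S. Green.
Markoff random processes and the statistical mechanics of time-dependent phenomena. II.
\emph{J. Chem. Phys.}, 22:398--413, 1954.

\bibitem{hairermajda}
M.~Hairer and A.~J. Majda.
A simple framework to justify linear response theory.
\emph{Nonlinearity}, 23:909--922, 2010.

\bibitem{hsy}
B.~R. Hunt, T.~Sauer, and J.~A. Yorke.
Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces.
\emph{Bull. Amer. Math. Soc.}, 27:217--238, 1992.

\bibitem{jpr}
V.~Jak\v si\'c, C.-A. Pillet, and L.~Rey-Bellet.
Entropic fluctuations in statistical mechanics I. Classical dynamical systems.
\emph{Nonlinearity}, 24:699--763, 2011.

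\bibitem{kakutani}
S.~Kakutani.
On equivalence of infinite product measures.
\emph{Ann. of Math.}, 49:214--224, 1948.

\bibitem{vankampen}
N.~G. van Kampen.
The case against linear response theory.
\emph{Physica Norvegica}, 5:279--284, 1971.

\bibitem{kozlovtreschev}
V.~V. Kozlov and D.~V. Treschev.
Weak convergence of solutions of the Liouville equation for nonlinear Hamiltonian systems.
\emph{Theoret. and Math. Phys.}, 134:339--350, 2003.

\bibitem{kubo}
R.~Kubo.
Statistical-mechanical theory of irreversible processes. I.
\emph{J. Phys. Soc. Japan}, 12:570--586, 1957.

\bibitem{kth}
R.~Kubo, M.~Toda, and N.~Hashitsume.
\emph{Statistical Physics II: Nonequilibrium Statistical Mechanics}.
Springer, second edition, 1991.

\bibitem{mprv}
U.~Marini Bettolo Marconi, A.~Puglisi, L.~Rondoni, and A.~Vulpiani.
Fluctuation-dissipation: response theory in statistical physics.
\emph{Phys. Rep.}, 461:111--195, 2008.

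\bibitem{markusmeyer}
L.~Markus and K.~R. Meyer.
Generic Hamiltonian dynamical systems are neither integrable nor ergodic.
\emph{Mem. Amer. Math. Soc.}, 144, 1974.

\bibitem{mcdiarmid}
C.~McDiarmid.
On the method of bounded differences.
In \emph{Surveys in Combinatorics, 1989}, 148--188. Cambridge University Press, 1989.

\bibitem{ruelle97}
D.~Ruelle.
Differentiation of SRB states.
\emph{Comm. Math. Phys.}, 187:227--241, 1997.

\bibitem{ruelle09}
D.~Ruelle.
A review of linear response theory for general differentiable dynamical systems.
\emph{Nonlinearity}, 22:855--870, 2009.

\bibitem{schumaker}
L.~L. Schumaker.
\emph{Spline Functions: Basic Theory}.
Cambridge University Press, third edition, 2007.

\bibitem{thomine}
D.~Thomine.
Keplerian shear in ergodic theory.
\emph{Ann. H. Lebesgue}, 3:649--676, 2020.

\bibitem{wormellgottwald}
C.~L. Wormell and G.~A. Gottwald.
Linear response for macroscopic observables in high-dimensional systems.
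\emph{Chaos}, 29:113127, 2019.

\end{thebibliography}

\end{document}
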